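\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Spectral gap of block shuffles]{Spectral gap of block shuffles on large hypergraphs: two particles suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the block shuffle on a weighted hypergraph, the labels in each hyperedge are permuted uniformly at a rate equal to its weight. Caputo's conjecture, the hypergraph version of Aldous' spectral gap conjecture, asserts that this process has the spectral gap of a single label. For every weighted hypergraph on $n\ge n_0$ vertices, where $n_0$ is an absolute constant, we prove the conjectured inequality in all nontrivial irreducible representations of the symmetric group but one, namely $(n-2,2)$. Hence the spectral gap of the block shuffle is exactly that of the two-particle exclusion process. Nothing is assumed on the sizes, weights or intersections of the hyperedges. The proof does not use the octopus inequality. It adapts the hidden parameter approach to stochastic exchange models.
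\end{abstract}
\maketitle

\section{Introduction. From exchange models to block shuffles}

\subsection{The block shuffle}
Let $V$ be a set of $n$ vertices, each carrying a different label, and let $w=(w_B)_{B\subseteq V}$ be nonnegative weights. At rate $w_B$, the labels in the \emph{block} $B$ are rearranged by a uniformly random permutation. This Markov chain on $n!$ states is the \emph{block shuffle} on the weighted hypergraph $(V,w)$. When only blocks of size two, or \emph{edges}, have positive weight, it is the interchange process.

The chain is reversible with respect to the uniform measure, and we write $\gap(w)$ for its spectral gap. A single label performs a random walk, whose spectral gap we call $\gap_1(w)$. The unordered positions of $\ell$ labels perform the $\ell$-particle exclusion process, with spectral gap $\gap_\ell(w)$. One always has $\gap(w)\le\gap_\ell(w)$.

\subsubsection{Spectral gap identities}
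On graphs, $\gap(w)=\gap_1(w)$. This was conjectured by Aldous and proved by Caputo, Liggett and Richthammer \cite{CLR} through the octopus inequality. Caputo conjectured the same identity on all weighted hypergraphs; see \cite[Conjecture 1.7]{BC} and \cite{AKP}. It is known when $w_B$ depends only on $|B|$ \cite{BC}. Alon, Kozma and Puder \cite{AKP} proved it when every block consists of a fixed set and at most two more vertices, for certain trees of blocks, and when all blocks have size at least $n-1$.

A parallel theory concerns the Kipnis--Marchioro--Presutti (KMP) model and other stochastic exchange models, in which blocks redistribute energy rather than labels. Kim, Quattropani and Sau \cite{KQS} compared their spectral gaps with that of the random walk on any graph, using the hidden parameter models of \cite{DFG,GRT}. Caputo, Quattropani and Sau \cite{CQS} then showed that, for these models, two particles determine the gap on any hypergraph. Both the KMP and the block shuffle spectra sit inside that of a walk on the unitary group, for which Alon and Puder \cite{AP} conjecture a two-particle identity. For the block shuffle on a general hypergraph, we know of no earlier exact reduction to a bounded number of particles.

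\subsubsection{Main result}
For a partition $\mu$ of $n$, let $\lambda_\mu(w)$ be the smallest eigenvalue of minus the generator in the irreducible representation $S^\mu$ of the symmetric group. Then
\[
\gap(w)=\min_{\mu\ne(n)}\lambda_\mu(w),\qquad \gap_1(w)=\lambda_{(n-1,1)}(w),
\]
and Caputo's conjecture says that $\lambda_\mu(w)\ge\gap_1(w)$ for all $\mu\neq(n)$.

\begin{theorem}\label{th:main}
There is an absolute constant $n_0$ such that, for all $n\ge n_0$ and all nonnegative weights $w$,
\begin{equation}\label{eq:main}
\lambda_\mu(w)\ge\gap_1(w)\qquad\text{for all }\mu\notin\{(n),\,(n-2,2)\}.
\end{equation}
Consequently, $\gap(w)=\gap_\ell(w)=\gap_2(w)$ for all $2\le\ell\le n-2$.
\end{theorem}

Thus the gap of a chain on $n!$ states is that of a chain on $\binom n2$ states. This is the analogue of the identity in \cite{CQS} for particles that exclude, rather than attract, each other. Inequality \eqref{eq:main} is an equality for every $\mu\ne(n)$ when $V$ is the only block.

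Theorem \ref{th:main} falls short of Caputo's conjecture in two respects: it says nothing about $\mu=(n-2,2)$, and $n_0$ is a large constant that we do not compute. For $n\ge n_0$, the conjecture becomes equivalent to $\gap_2(w)=\gap_1(w)$.

\subsection{Proof strategy and hidden parameters}
In \cite{KQS,CQS}, an eigenfunction is turned into a polynomial in hidden parameters, one per vertex, and is controlled by their spatial variance. This relies on the hidden parameters being updated by random convex combinations, which is no longer the case for exclusion. We use two substitutes, according to the \emph{degree} $k=n-\mu_1$.

\subsubsection{Large degree}
We write the eigenfunction as a multilinear form in one complex unit vector per vertex, and evaluate the eigenvalue equation where the form is largest. The maximizer gives an embedding $m$ of $V$ in a Euclidean space, with variance of order $k$. Symmetrizing a block $B$ with $|B|\ge3$ lowers the value of the form by a factor exponential in the variance of $m$ on $B$. This fails for edges, so we first trade edges for random perturbations of the other blocks. The factor $k$ pays for all constants, except on blocks that carry nearly all the variance. These need a separate estimate.

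\subsubsection{Bounded degree}
We test the eigenfunction against tensor products of vectors, and let each vector evolve by averaging on the updated blocks. The squared norm of one centered vector decays at rate at least $\gap_1(w)$, so $k\ge3$ vectors leave some room. The error in this evolution involves tensors with one more factor pinned at a vertex, and we argue by downward induction on the number of pinned factors.

\subsection{Organization of the paper}
Section \ref{sec:setting} fixes notation and reduces Theorem \ref{th:main} to two statements, one for each regime. Section \ref{sec:hidden} introduces the two kinds of hidden parameters and the resulting bounds on eigenfunctions. The two statements are proved in Section \ref{sec:proofs}.

\section{General setting and main results}\label{sec:setting}

\subsection{Projections and variances}
Let $\fS_B$ be the group of permutations of $B\subseteq V$, and set
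\[
P_B=\frac1{|B|!}\sum_{\sigma\in\fS_B}\sigma,\qquad Q_B=1-P_B,\qquad H_w=\sum_Bw_BQ_B .
\]
In every unitary representation, $P_B$ and $Q_B$ are orthogonal projections, and $Q_B=0$ if $|B|\le1$. Inequalities between such operators are meant in all unitary representations. The number $\lambda_\mu(w)$ is the smallest eigenvalue of $H_w$ on $S^\mu$.

For a nonempty block $B$ we always write
\[
b=|B|,\qquad s=n-b,\qquad \pi_B=\frac{\mathbf 1_B}{b},\qquad \omega_B=\frac1b-\frac1n=\frac{s}{bn}.
\]
Let $u$ map $V$ to a Euclidean space, and let $\bar u_B$ be its mean on $B$. Define
\[
\Var_B(u)=\sum_{x\in B}|u_x-\bar u_B|^2,\qquad
\cM_B(u)=\sum_{x\notin B}|u_x|^2+\omega_B\Big(\sum_{x\in B}|u_x|\Big)^2 .
\]
We omit the subscript of $\Var_B$ and $\bar u_B$ when $B=V$. Note that $\Var(\pi_B)=\omega_B$, and that $\cM_B^{1/2}$ is a seminorm, nondecreasing in each $|u_x|$. The action of $P_B$ on such maps is denoted by $p_B$; it replaces $u$ by $\bar u_B$ on $B$. We set $q_B=1-p_B$.

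We have $\Var(p_Bu)=\Var(u)-\Var_B(u)$, and $\Var_B(u)\ge\sum_i\Var_{A_i}(u)$ for disjoint subsets $A_i$ of $B$. The Poincar\'e inequality for the random walk, applied to each coordinate, reads
\begin{equation}\label{eq:poincare}
\gap_1(w)\Var(u)\le\sum_Bw_B\Var_B(u).
\end{equation}
The next lemma lets us avoid test functions for which $\Var(p_Bu)$ is small by cancellation.

\begin{lemma}[Folding]\label{lem:fold}
Let $r_x=|u_x-\bar u|$. Then $\Var_B(r)\le\Var_B(u)$, and
\[
\cM_B(r)\le3\Var(p_Bu)+2\Var(p_Br),\qquad
\cM_B(\bar r\,\mathbf 1_V)\le4\Var(p_Bu)+4\Var(p_Br).
\]
\end{lemma}
\begin{proof}
The first claim follows from $|r_x-r_y|\le|u_x-u_y|$. For the others we may assume $S=V\setminus B\neq\emptyset$. We have $\Var(p_Bu)\ge\sum_Sr_x^2\ge s\bar r_S^2$ and $\Var(p_Br)\ge\frac{sb}n(\bar r_B-\bar r_S)^2$. Hence
\[
\omega_B\Big(\sum_Br_x\Big)^2=\frac{sb}{n}\,\bar r_B^2\le2\Var(p_Br)+2\Var(p_Bu).
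\]
Finally, $\cM_B(\bar r\,\mathbf 1_V)\le2s\bar r^2\le4\sum_Sr_x^2+4\sum_S(r_x-\bar r)^2$.
\end{proof}

\subsection{Main results}

\begin{theorem}[Large degree]\label{th:large}
There is an absolute constant $K$ such that $\lambda_\mu(w)\ge\gap_1(w)$ for all $n$, all $w$, and all $\mu$ with $n-\mu_1\ge K$.
\end{theorem}

\begin{theorem}[Bounded degree]\label{th:bounded}
For every $k\ge3$ there is $n_0(k)$ such that $\lambda_\mu(w)\ge\gap_1(w)$ for all $n\ge n_0(k)$, all $w$, and all $\mu$ with $n-\mu_1=k$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
For large $n$, the two theorems cover all degrees $k\ge3$, and $k=1$ is trivial. The partition $(n-2,1,1)$ is handled by a standard argument. This representation is the exterior square of the space of centered functions. Neither the range of $q_B$ nor its exterior square has a nonzero $\fS_B$-invariant vector, so $P_B$ acts as $p_B\otimes p_B\le p_B\otimes1$, and \eqref{eq:poincare} applies. This proves \eqref{eq:main}. The last claim follows because the $\ell$-particle exclusion process is the direct sum of the $S^{(n-i,i)}$ with $0\le i\le\min\{\ell,n-\ell\}$.
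\end{proof}

\section{Hidden parameters and control on eigenfunctions}\label{sec:hidden}

The letters $c,C$ denote positive constants that may change from line to line. They are absolute in Sections \ref{sec:complex}, \ref{sec:edges} and \ref{sec:prooflarge}, and depend only on $k$ in Sections \ref{sec:real} and \ref{sec:proofbounded}.

\subsection{Complex hidden parameters}\label{sec:complex}
The norm of a multilinear form on $\C^d$ is its largest modulus on unit vectors. By Banach's theorem \cite{Ban}, a symmetric multilinear form attains its norm at a point whose arguments are all equal. Carando and Rodr\'iguez \cite{CR} showed that, with three or more complex arguments, it is attained only at collinear ones, and they gave a stability version. We need the following quadratic form of their result. Matrices carry the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:trilinear}
If $G$ is a symmetric trilinear form on $\C^d$ of norm at most $1$, and $v_1,v_2,v_3$ are unit vectors, then $|G(v_1,v_2,v_3)|\le1-c\,|v_1v_1^*-v_2v_2^*|^2$.
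\end{lemma}
\begin{proof}
We may assume that $v_1,v_2$ are not collinear. Up to phases, they equal $e\cos\varphi\pm e'\sin\varphi$ with $e,e'$ orthonormal and $0<\varphi\le\pi/4$. Then $|v_1v_1^*-v_2v_2^*|^2\le8\sin^2\varphi$ and
\[
G(v_1,v_2,v_3)=G(e,e,v_3)\cos^2\varphi-G(e',e',v_3)\sin^2\varphi .
\]
So it suffices to show that $\min\{|G(e,e,v_3)|,|G(e',e',v_3)|\}\le1-c$. Only a space of dimension at most three is involved. By compactness, we just have to rule out that both moduli equal $1$.

Suppose they do, and change the phases of $e,e'$ so that both values are $1$. A linear functional of norm at most $1$ that equals $1$ at a unit vector $a$ must be $a^*$. Thus $G(e,\cdot,v_3)=e^*$, and $G(e,e',v_3)=0$. It follows that $G(h,h,v_3)=1$, hence $G(h,h,\cdot)=v_3^*$, for all $h=e\cos t+e'\sin t$. Therefore $G(e,e',\cdot)=0$, and $v_3^*e=G(e',e',e)=0$. Now $h_\zeta=\sqrt{2/3}\,e+\zeta\sqrt{1/3}\,v_3$ is a unit vector for $|\zeta|=1$. The average of $\bar\zeta\,G(h_\zeta,h_\zeta,h_\zeta)$ over the unit circle is $2/\sqrt3>1$, a contradiction.
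\end{proof}

We will use twice that, for any $u$, a block with $b\ge3$ contains disjoint triples $T_i$ such that
\begin{equation}\label{eq:triples}
\sum_i\Var_{T_i}(u)\ge\tfrac12\Var_B(u).
\end{equation}
Indeed, for $\lfloor b/3\rfloor$ random disjoint triples, the left-hand side has mean $\frac{2\lfloor b/3\rfloor}{b-1}\Var_B(u)$.

\begin{proposition}\label{pr:max}
Let $k=n-\mu_1\ge4$. For any weights $w$, there are a map $m$ from $V$ to a Euclidean space and numbers $\eps_B\in[0,1]$, $B\subseteq V$, such that
\[
\bar m=0,\qquad |m_x|^2\le2,\qquad |m_x-m_y|^2\le2,\qquad k\le\Var(m)\le2k,
\]
and $\lambda_\mu(w)\ge\sum_Bw_B(1-\eps_B)$. Moreover, for $|B|\ge3$,
\begin{equation}\label{eq:eps}
\eps_B\le e^{-c\Var_B(m)},\qquad \eps_B\le\frac Ck\,\cM_B(m)\,e^{-c\Var_B(m)}.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1. The maximizer.} Let $\mu$ have $d$ rows. Given $v=(v_x)\in(\C^d)^V$ and a tableau of shape $\mu$ with entries in $V$, take the product over its columns $A$ of the minors $\det(v_x^i)_{i\le|A|,\,x\in A}$. These products are the polytabloids, and they span a copy of $S^\mu$. Every $g$ in their span is linear in each $v_x$ and satisfies
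\begin{equation}\label{eq:cov}
g\big((Lv_x)_{x\in V}\big)=g(v)\prod_iL_{ii}^{\mu_i}\qquad\text{for all lower triangular }L .
\end{equation}
Choose $g$ of norm $1$ with $H_wg=\lambda_\mu(w)g$, and unit vectors $v_x$ with $g(v)=1$. Set $\eps_B=|P_Bg(v)|\le1$. Evaluating the eigenvalue equation at $v$ gives $\lambda_\mu(w)\ge\sum_Bw_B(1-\eps_B)$.

As a function of its $x$-th argument alone, the others being fixed at $v$, the form $g$ equals $v_x^*$. Differentiating \eqref{eq:cov} at $L=1$ therefore gives $\sum_x\overline{v_x^i}\,v_x^l=\mu_i\mathbf 1_{i=l}$ for $i\ge l$. That is, $\sum_xv_xv_x^*=\diag(\mu)$, a moment map identity of the kind familiar from \cite{KN}. Define
\[
m_x=v_xv_x^*-\tfrac1n\diag(\mu).
\]
Then $\bar m=0$, the two pointwise bounds hold, and $\Var(m)=n-\frac1n\sum_i\mu_i^2\in[k,2k]$. Write $v_x=(v_x^1,v_x')$ with $v_x'\in\C^{d-1}$. Since $\mu_i\le n/2$ for $i\ge2$,
\begin{equation}\label{eq:vprime}
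|v_x'|\le2|m_xv_x|\le2|m_x| .
\end{equation}

\smallskip\noindent
\emph{Step 2. The first bound.} Take triples as in \eqref{eq:triples} for $u=m$. The form $P_Bg$ has norm at most $1$ and is symmetric within each triple. By Lemma \ref{lem:trilinear}, fixing the arguments in $T_i$ at their values $v_x$ multiplies the norm by at most $e^{-c\Var_{T_i}(m)}$. Doing so for one triple after another gives $\eps_B\le e^{-c\Var_B(m)}$.

\smallskip\noindent
\emph{Step 3. The second bound.} By \eqref{eq:cov}, $g$ is homogeneous of degree $k$ in the primed variables. If $|\tilde v_x^1|\le1$ for all $x$ and $\Sigma=\sum_x|\tilde v_x'|^2$, it follows that
\begin{equation}\label{eq:homog}
|g(\tilde v)|\le\inf_{t>0}t^{-k}\prod_x\big(1+t^2|\tilde v_x'|^2\big)^{1/2}\le(e\Sigma/k)^{k/2}.
\end{equation}
For $\zeta\in\C^{d-1}$, let $G(\zeta)$ be the value of $g$ when $v_x$ is replaced by $(1,\zeta)$ for all $x\in B$. By \eqref{eq:cov}, $g$ is invariant under the shear $\tilde v_x'\mapsto\tilde v_x'-\tilde v_x^1\zeta$. Applying \eqref{eq:homog} with and without this shear, we get, for $|\zeta|\le R$,
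\[
|G(\zeta)|\le\Theta(R)\coloneqq\Big(\frac{2e}k\Big(\sum_{x\notin B}|v_x'|^2+\min\{b,s\}R^2\Big)\Big)^{k/2}.
\]
With the arguments outside $B$ fixed, there are symmetric $i$-linear forms $G_i$ on $\C^{d-1}$ such that
\[
P_Bg(v)=\sum_{J\subseteq B}G_{|J|}\big((v_x')_{x\in J}\big)\prod_{x\in B\setminus J}v_x^1,\qquad
G(\zeta)=\sum_{i=0}^b\binom biG_i(\zeta,\dots,\zeta).
\]
Cauchy's estimate and Banach's theorem give $\binom bi\|G_i\|\le\Theta(R)R^{-i}$. Let $\rho$ be the mean of $|v'_x|$ over $B$. By Maclaurin's inequality, $\eps_B\le\Theta(R)\sum_i(\rho/R)^i$. Let $R\downarrow2\rho$, and use \eqref{eq:vprime} and $\min\{b,s\}\le2b^2\omega_B$. This yields $\eps_B\le2(C\cM_B(m)/k)^{k/2}$. As $\eps_B\le1$ and $k\ge4$, we obtain $\eps_B\le C(\cM_B(m)/k)^2$. The geometric mean of this bound and that of Step 2 is the second claim in \eqref{eq:eps}.
\end{proof}

\subsection{An approximate hidden parameter model}\label{sec:real}
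Fix $k=n-\mu_1\ge3$. By Young's rule, $S^\mu$ occurs in the space of functions of $k$ distinct vertices, but not in that of $k-1$. Summation over one coordinate commutes with $\fS_V$. Hence there is a nonzero $f:V^k\to\R$ with $H_wf=\lambda_\mu(w)f$, which vanishes when two coordinates coincide and has zero sum in each coordinate. In particular, $\langle f,a^1\otimes\dots\otimes a^k\rangle$ does not change when constants are added to the vectors $a^i\in\R^V$.

For $0\le j\le k$, let $N_j$ be the maximum of $|\langle f,a^1\otimes\dots\otimes a^k\rangle|$ over vectors of Euclidean norm at most $1$, at least $j$ of which are Dirac masses. By convexity, the bound $N_j$ also holds when these $j$ vectors are probability vectors. Set $N_{k+1}=0$. For $a\in\R^V$, define
\begin{equation}\label{eq:seminorm}
|a|_B^2\coloneqq\Var(p_Ba)+\omega_B\Var_B(a)\le3\cM_B(a),
\end{equation}
where the inequality follows from $p_Ba=a\mathbf 1_{V\setminus B}+(\sum_Ba_x)\pi_B$.

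\begin{lemma}\label{lem:block}
For $a^1,\dots,a^k\in\R^V$,
\begin{equation}\label{eq:expand}
\Big\langle f,P_B\bigotimes_ia^i\Big\rangle=\sum_{I\subseteq[k]}\kappa_I\Big\langle f,\bigotimes_{i\in I}\pi_B\otimes\bigotimes_{i\notin I}p_Ba^i\Big\rangle,
\end{equation}
where $\kappa_I$ is an $\fS_B$-invariant multilinear function of $(q_Ba^i)_{i\in I}$ with $|\kappa_I|\le C\prod_{i\in I}|q_Ba^i|$. In particular, \eqref{eq:expand} has modulus at most $CN_0\prod_i|a^i|_B$.
\end{lemma}
\begin{proof}
Write $\sigma a^i=p_Ba^i+\sigma q_Ba^i$ for $\sigma\in\fS_B$, and expand. Only tuples of distinct vertices matter, so we may set $\kappa_I=0$ if $l=|I|>b$. Otherwise, on such tuples, the average of $\bigotimes_{i\in I}\sigma q_Ba^i$ equals $\kappa_I\pi_B^{\otimes I}$, with
\[
\kappa_I=\frac{b^l}{b(b-1)\cdots(b-l+1)}\sum_{(x_i)\in B^I\text{ distinct}}\ \prod_{i\in I}(q_Ba^i)_{x_i}.
\]
The prefactor is at most $l^l$. By inclusion--exclusion, the sum is a combination with bounded coefficients, over partitions of $I$, of the products over the parts $J$ of $\sum_x\prod_{i\in J}(q_Ba^i)_x$. This factor vanishes if $|J|=1$, and has modulus at most $\prod_{i\in J}|q_Ba^i|$ otherwise. For the last claim, center all vectors on the right-hand side of \eqref{eq:expand}.
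\end{proof}

Fix $0\le j\le k$. A \emph{state} of the model consists of a probability measure $\nu$ on $j$-tuples of distinct vertices, vectors $\theta,z^{j+1},\dots,z^k\in\R^V$, and a positive semidefinite matrix $Y$. Initially, $x_1,\dots,x_j$ are distinct, the $z^i$ are unit vectors, and
\[
\nu=\delta_{x_1}\otimes\dots\otimes\delta_{x_j},\qquad\theta=\sum_{i\le j}\delta_{x_i},\qquad Y=\theta\theta^T+\sum_{i>j}z^i(z^i)^T .
\]
An update at $B$ leads to the state
\[
\nu'=P_B\nu,\quad\theta'=p_B\theta,\quad(z^i)'=p_Bz^i,\quad Y'=p_BYp_B+\tfrac1{50}\tr(q_BY)\,\pi_B\pi_B^T .
\]
The rule for $Y$ is modeled on the second moments of the KMP hidden parameters \cite{KQS,CQS}. To each state we attach
\[
\psi=\nu\otimes z^{j+1}\otimes\dots\otimes z^k,\qquad\Phi=\tr(q_VY),\qquad E=\mathsf H(\nu)+\sum_{i>j}\big(1-|z^i|^2\big),
\]
where $\mathsf H$ is the Shannon entropy. Along any sequence of updates, $E$ is nondecreasing and lies in $[0,k+k\log n]$, the inequality $Y\ge\theta\theta^T+\sum_iz^i(z^i)^T$ persists, and
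\begin{equation}\label{eq:Phi}
\Phi'=\Phi-\big(1-\tfrac{\omega_B}{50}\big)\tr(q_BY)\in\big[\tfrac{\omega_B}{50}\Phi,\,\Phi\big],\qquad\Phi\le k .
\end{equation}

\begin{lemma}\label{lem:control}
Consider the state reached after any finite sequence of updates, and let primes refer to one more update at $B$. Then
\begin{align}
|\langle f,P_B\psi-\psi'\rangle|&\le CN_{j+1}(E'-E),\label{eq:error}\\
|\langle f,P_B\psi\rangle|&\le CN_0\big(\Phi'+s/n^2\big)^{3/2}.\label{eq:terminal}
\end{align}
\end{lemma}
\begin{proof}
\emph{Step 1. Proof of \eqref{eq:error}.} Apply \eqref{eq:expand} to $\delta_{y_1}\otimes\dots\otimes\delta_{y_j}\otimes z^{j+1}\otimes\dots\otimes z^k$, and integrate against $\nu(y)$. The terms with $I\subseteq[j]$ add up to $\langle f,\psi'\rangle$. In every other term, the bracket contains at least $j+1$ probability vectors, so it is bounded by $N_{j+1}$.

If $I\setminus[j]$ has two or more elements, then $|\kappa_I|\le C\sum_i\Var_B(z^i)$. Suppose that $I\setminus[j]=\{i\}$. The bracket is constant on the $\fS_B$-orbit of $y$, and $\kappa_I$ averages to zero on this orbit, by invariance and $p_Bq_Bz^i=0$. We may thus replace $\nu$ by $\nu-P_B\nu$, and the term is at most $CN_{j+1}\|\nu-P_B\nu\|_1|q_Bz^i|$. By Pinsker's inequality, $\|\nu-P_B\nu\|_1^2\le2(\mathsf H(\nu')-\mathsf H(\nu))$. Since $|q_Bz^i|^2=\Var_B(z^i)=|z^i|^2-|p_Bz^i|^2$, \eqref{eq:error} follows.

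\smallskip\noindent
\emph{Step 2. The structure of $\nu$.} The pointwise bound $\nu\le\theta^{\otimes j}$ holds initially, and updates preserve it by Maclaurin's inequality. This is the usual negative correlation of exclusion particles \cite[Chapter VIII]{Lig}. We claim that
\begin{equation}\label{eq:structure}
\nu=a^1\otimes\dots\otimes a^j+\sum_\alpha\xi_\alpha\otimes\xi_\alpha\otimes R_\alpha,
\end{equation}
where the two copies of $\xi_\alpha$ occupy a pair of slots depending on $\alpha$, and
\begin{equation}\label{eq:structure2}
0\le a^i\le\theta,\qquad|R_\alpha|\le C\theta^{\otimes(j-2)},\qquad\sum_\alpha\xi_\alpha\xi_\alpha^T\le k^2\big(\diag(\theta^2)+50Y\big).
\end{equation}
The first two bounds are pointwise, and the third is between quadratic forms. For $j\le1$, or initially, the sum over $\alpha$ is empty.

Suppose that the claim holds, and update at a block $A$. Let $\vartheta=\bar\theta_A$ and $\nu^+=P_A\nu$. Since $p_A^{\otimes j}\nu^+=p_A^{\otimes j}\nu$, we have
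\[
\nu^+=p_A^{\otimes j}\nu+(\nu^+-p_A^{\otimes j}\nu^+).
\]
The first term is obtained by applying $p_A$ in every slot of \eqref{eq:structure}, which preserves the two pointwise bounds.

For the second term, write $\nu^+=\sum_{I\subseteq[j]}\chi_I\otimes\nu_I$. Here $\chi_I$ is the indicator of the tuples of distinct vertices in $A^I$, and $\nu_I$ is supported on $(V\setminus A)^{[j]\setminus I}$ with $0\le\nu_I\le\vartheta^{|I|}\theta^{\otimes([j]\setminus I)}$. By inclusion--exclusion, $\chi_I$ is a bounded combination of tensor products of factors $\sum_{x\in A}\delta_x^{\otimes l}$. In each factor, expand $\delta_x=\pi_A+q_A\delta_x$. The terms containing no $q_A\delta_x$ add up to $p_A^{\otimes j}\nu^+$. A factor containing $q_A\delta_x$ exactly once sums to zero. Every remaining term therefore has a factor containing it at least twice, and is of the form $\sum_{x\in A}q_A\delta_x\otimes q_A\delta_x\otimes\chi_x\otimes\nu_I$, with $\chi_x$ supported on $A^{|I|-2}$ and $|\chi_x|\le C$. The last bound uses $\sum_x|(q_A\delta_x)_y|\le2$.

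So the second term contributes to \eqref{eq:structure} one summand for each $x\in A$ and each pair of slots, with $\xi=\vartheta q_A\delta_x$ and $|R|\le C(p_A\theta)^{\otimes(j-2)}$. These summands add $\binom j2\vartheta^2q_A$ to $\sum\xi\xi^T$. The third bound in \eqref{eq:structure2} is then preserved, because $\Var_A(\theta)\le\tr(q_AY)$ and
\[
p_A\diag(\theta^2)p_A+\vartheta^2q_A=\diag\big((p_A\theta)^2\big)+\Var_A(\theta)\,\pi_A\pi_A^T .
\]

\smallskip\noindent
\emph{Step 3. Proof of \eqref{eq:terminal}.} Put $\Lambda^2=\Phi'+s/n^2\le C$. The trace of the quadratic form $|\cdot|_B^2$ against $Y$ is at most $50\Phi'$, so $|z^i|_B\le C\Lambda$. Since $\theta\ge0$ and $\bar\theta=j/n$,
\[
\cM_B(\theta)=\sum_{x\notin B}\theta_x^2+\frac{sb}n\,\bar\theta_B^2\le2\Var(p_B\theta)+4s\bar\theta^2\le C\Lambda^2 .
\]
By \eqref{eq:seminorm}, $|a|_B\le C\Lambda$ whenever $|a|\le\theta$ pointwise, and also $\sum_x\theta_x^2|\delta_x|_B^2\le C\Lambda^2$. With \eqref{eq:structure2}, this gives $\sum_\alpha|\xi_\alpha|_B^2\le C\Lambda^2$.

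Now apply Lemma \ref{lem:block} to each term of \eqref{eq:structure}, tensored with the $z^i$. The first term contributes at most $CN_0\Lambda^k\le CN_0\Lambda^3$. The sum over $\alpha$ contributes a factor $C\Lambda^2$, and we need one more factor $\Lambda$. If $j=2$, it comes from $z^k$, as $k\ge3$. If $j\ge3$, write $R_\alpha=\sum_{y\in V^{j-3}}R_\alpha(\cdot,y)\otimes\delta_y$, and use $|\delta_x|_B\le C$ together with $\sum_y|R_\alpha(\cdot,y)|_B\le C\Lambda(\sum_x\theta_x)^{j-3}\le C\Lambda$.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Trading edges for larger blocks}\label{sec:edges}
We abbreviate $A\cup\{x\}$ to $Ax$, and similarly for other unions.

\begin{lemma}\label{lem:operator}
Let $x,y\notin A$ be distinct. Then
\begin{align}
Q_{Ax}+Q_{Ay}&\ge\tfrac12Q_{Axy}\qquad\text{if }A\ne\emptyset,\label{eq:op1}\\
Q_{Ax}+3Q_{xy}&\ge\tfrac56Q_A+\tfrac16Q_{Axy}.\label{eq:op2}
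\end{align}
\end{lemma}
\begin{proof}
It suffices to prove \eqref{eq:op1} in the regular representation of $\fS_{Axy}$. There, $P_{Ax}$ and $P_{Ay}$ project onto functions of the label at $y$ and at $x$, respectively. Two centered functions of this kind have correlation at most $1/(|A|+1)\le1/2$ in modulus. Hence $P_{Ax}+P_{Ay}\le3/2$ on centered functions, which is \eqref{eq:op1}.

Inequality \eqref{eq:op2} is trivial if $A=\emptyset$. Otherwise, take a vector $g$ and let $h=P_Ag$. The transposition $(x\,y)$ commutes with $P_A$ and conjugates $Q_{Ax}$ to $Q_{Ay}$, so $\|Q_{Ay}h\|\le\|Q_{Ax}h\|+2\|Q_{xy}g\|$. By \eqref{eq:op1}, $\|Q_{Axy}h\|^2\le6\|Q_{Ax}h\|^2+16\|Q_{xy}g\|^2$. That is, $Q_{Axy}-Q_A\le6(Q_{Ax}-Q_A)+16Q_{xy}$.
\end{proof}

Until the end of Section \ref{sec:prooflarge}, $e,e'$ denote edges of positive weight and $B$ denotes a block with $|B|\ge3$. Let $D_x=\sum_{e\ni x}w_e$. Call $e$ \emph{dominant} if $w_e>D_x/2$ at both its endpoints. Dominant edges form a matching, and we write $x'$ for the partner of a matched vertex $x$. Set
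\[
\partial B=\{x\in B:\ x\text{ is matched},\ x'\notin B\},\qquad W_x=\sum_{B:\,x\in\partial B}w_B,
\]
and $\varrho_x=\min\{1,w_{xx'}/W_x\}$, with $\varrho_x=1$ if $W_x=0$. Thus $W_x\varrho_x\le w_{xx'}$, with equality if $\varrho_x<1$.

Independently for each $x\in\partial B$, put $x$ in $J^-$ with probability $5\varrho_x/72$, put it in $J^+$ with probability $\varrho_x/72$, and do neither otherwise. Define the random block
\[
\tilde B=(B\setminus J^-)\cup\{x':x\in J^+\}.
\]
Applying \eqref{eq:op2} at one $x\in\partial B$ after another gives
\[
Q_B+\frac14\sum_{x\in\partial B}\varrho_xQ_{xx'}\ge\E\,Q_{\tilde B}.
\]
After summing against $w_B$, this uses at most half the weight of each edge. We spend the other half through \eqref{eq:op1}, and obtain
\[
H_w\ge H_{\tilde w}\coloneqq\sum_Bw_B\,\E\,Q_{\tilde B}+\sum_x\ \sum_{\{e,e'\}:\,e\cap e'=\{x\}}\frac{w_ew_{e'}}{8D_x}\,Q_{e\cup e'} .
\]
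Let $m$ and $\eps$ be given by Proposition \ref{pr:max} for the weights $\tilde w$, and set $\bar\eps_B=\E\,\eps_{\tilde B}$. Since $1-\eps_{e\cup e'}\ge c(\Var_e(m)+\Var_{e'}(m))$, we find
\begin{equation}\label{eq:lower}
\lambda_\mu(w)\ge\sum_Bw_B(1-\bar\eps_B)+c\,\cT,\qquad\cT\coloneqq\sum_x\sum_{e\ni x}w_e\Big(1-\frac{w_e}{D_x}\Big)\Var_e(m).
\end{equation}
Let $\Delta_x=|m_x-m_{x'}|^2$ if $x$ is matched, and $\Delta_x=0$ otherwise. Define
\[
X_B=\sum_{x\in\partial B}\varrho_x\Delta_x,\qquad Z_B=\Var_B(m)+X_B .
\]

\begin{lemma}\label{lem:random}
For $k$ large enough, $1-\bar\eps_B\ge c\min\{1,Z_B\}$. If moreover $Z_B\ge\sqrt k$, then $\bar\eps_B\le Ck^{-2}(\cM_B(m)+X_B)$.
\end{lemma}
\begin{proof}
Take triples $T_i\subseteq B$ as in \eqref{eq:triples}, and let
\[
U_1=\sum_{i:\,T_i\cap J^-=\emptyset}\Var_{T_i}(m),\qquad U_2=\frac12\sum_{x\in J^+}\Delta_x .
\]
Then $\Var_{\tilde B}(m)\ge U\coloneqq\max\{U_1,U_2\}$. Each $U_i$ is a sum of independent, nonnegative, uniformly bounded variables, with $\E U_1\ge c\Var_B(m)$ and $\E U_2\ge cX_B$. For each fixed $t>0$, we thus have $\E e^{-tU_i}\le e^{-c\,\E U_i}$.

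If $U_1>0$, then $|\tilde B|\ge3$. So \eqref{eq:eps} gives $\bar\eps_B\le e^{-c\Var_B(m)}$. Next, choose $y\in B$ contributing at most one third of $X_B$. With probability at least $1/2$, and independently of the other vertices, $y\notin J^-$. On this event, $|\tilde B|\ge3$ as soon as $J^+\setminus\{y\}\ne\emptyset$. Hence $1-\bar\eps_B\ge\frac12(1-e^{-cX_B})$. This proves the first claim.

Now let $Z_B\ge\sqrt k$. As $Z_B\le3b$, we have $b\ge\sqrt k/3\ge6$. Consider first the event $|J^-|\le b/2$. Since $|J^-|\le s$, on this event $|\tilde B|\ge3$ and $\omega_{\tilde B}\le4\omega_B\le4/b$. Writing $\Sigma=\sum_{x\notin B}|m_x|^2$, we also have
\[
\sum_{x\notin\tilde B}|m_x|^2\le3\Sigma+2\sum_{x\in J^-}\Delta_x,\qquad
\Big(\sum_{x\in\tilde B}|m_x|\Big)^2\le2\Big(\sum_{x\in B}|m_x|\Big)^2+2b\Sigma .
\]
Therefore $\cM_{\tilde B}(m)\le11\cM_B(m)+2\sum_{x\in J^-}\Delta_x$. Changing the choice made at one vertex changes $U$ by a bounded amount, so $\E[\mathbf 1_{x\in J^-}e^{-cU}]\le C\varrho_x\E e^{-cU}$. By the second bound in \eqref{eq:eps}, this event contributes to $\bar\eps_B$ at most
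\[
\frac Ck\big(\cM_B(m)+X_B\big)\,e^{-c\sqrt k}.
\]

The event $|J^-|>b/2$ has probability at most $e^{-cb}$. It is empty unless $s\ge b/2$, in which case $\omega_B\ge1/(3b)$. Since $\sum_x|m_x|^2\ge k$ and $|m_x|^2\le2$, either $\Sigma\ge k/2$ or $\sum_B|m_x|\ge ck$. Thus $k^{-2}\cM_B(m)\ge c\min\{1/k,1/b\}\ge c/b^2$, and the second claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:large}}\label{sec:prooflarge}
We modify $m$ into a test function for \eqref{eq:poincare}, and compare the result with \eqref{eq:lower}. Let $\eta\in(0,1)$ be a small absolute constant, fixed in Step 3. The constants $c,C$ do not depend on it.

\smallskip\noindent
\emph{Step 1. The test function.} Call a matched vertex $x$ \emph{weak} if $\varrho_x<\eta$. We sort dominant edges $e=\{x,x'\}$ into three types and define a map $a$ on them.
\begin{enumerate}
\item[(I)] Some weak endpoint $x$ satisfies $|m_x|\le2|m_{x'}|$. We \emph{mark} one such endpoint, and set $a=m$ on $e$.
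\item[(II)] Neither endpoint is weak. We set
\[
a_x=a_{x'}=\tfrac12(m_x+m_{x'})+\tfrac12\sqrt{\Delta_x}\,\xi_e,
\]
where the $\xi_e$ are orthonormal vectors, orthogonal to the range of $m$.
\item[(III)] In the remaining case, exactly one endpoint $x$ is weak, and $|m_x|>2|m_{x'}|$. We set $a_x=a_{x'}=m_x$.
\end{enumerate}
On unmatched vertices, $a=m$. For every vertex $y$,
\begin{equation}\label{eq:a}
|a_y-m_y|^2\le\Delta_y\mathbf 1_{y\text{ not weak}},\qquad|m_y|^2\le2|a_y|^2 .
\end{equation}
Moreover, $\Delta_y\le4|a_{y'}|^2$ on edges of types II and III, and $k/2\le\sum_y|a_y|^2\le4k$.

Let $r_y=|a_y-\bar a|$ and $u=(a,r)$. We first bound the mean of $a$. Since $\bar m=0$, $n|\bar a|$ is at most the sum of $\sqrt{\Delta_x}$ over the edges of types II and III. On an edge of type II, the $\xi_e$-component of $a-\bar a$ is $(\frac12-\frac1n)\sqrt{\Delta_x}$, so $\sqrt{\Delta_x}\le2(r_x+r_{x'})$. On an edge of type III, $\sqrt{\Delta_x}\le\frac32|a_x|\le\frac34(r_x+r_{x'}+2|\bar a|)$. Summing, $|\bar a|\le2\bar r+\frac34|\bar a|$. Hence $|a_y|\le r_y+8\bar r$ for all $y$.

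It follows that $ck\le\Var(u)\le Ck$. For any block $A$, write $\phi_A=\Var_A(u)/\Var(u)$. Lemma \ref{lem:fold} gives
\begin{equation}\label{eq:phi}
\phi_A\le\frac Ck\Var_A(a),\qquad1-\phi_A\ge\frac ck\,\cM_A(a).
\end{equation}

\smallskip\noindent
\emph{Step 2. The energy of edges.} Edges of types II and III have $\phi_e=0$. By \eqref{eq:a} and the definition of dominance,
\begin{align*}
\sum_{e\text{ not dominant}}w_e\Var_e(a)
&\le2\sum_{e\text{ not dominant}}w_e\Var_e(m)+2\sum_{y\text{ matched}}(D_y-w_{yy'})\Delta_y\\
&\le C\cT .
\end{align*}
Let $X_B^{\rm I}$ be the part of the sum $X_B$ coming from edges of type I, and let $X_B^\ast$ be the part coming from marked vertices. Marked vertices are weak, so
\[
\sum_{x\text{ marked}}w_{xx'}\Delta_x=\sum_Bw_BX_B^\ast\ge\frac12\sum_Bw_BX_B^{\rm I}.
\]
Edges of type I contribute at most $C/k$ times the left-hand side to $\sum_ew_e\phi_e$. Thus \eqref{eq:poincare} gives, for an absolute constant $C_1$,
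\[
\gap_1(w)\le\frac{C\cT}k+\sum_Bw_B\Big(\phi_B+\frac{C_1X_B^\ast-X_B^{\rm I}}k\Big).
\]
By \eqref{eq:lower}, it remains to show that, for large $k$ and every $B$ with $|B|\ge3$,
\begin{equation}\label{eq:goal}
\phi_B+\frac{C_1X_B^\ast-X_B^{\rm I}}k\le1-\bar\eps_B .
\end{equation}

\smallskip\noindent
\emph{Step 3. Proof of \eqref{eq:goal}.} The partners of the vertices in $\partial B$ are distinct and lie outside $B$. Hence
\[
X_B^\ast\le9\eta\,\cM_B(a),\qquad X_B-X_B^{\rm I}\le4\cM_B(a),
\]
and \eqref{eq:a} gives $\cM_B(m)\le2\cM_B(a)$. By \eqref{eq:phi}, we can fix $\eta$ so that $C_1X_B^\ast/k\le\frac12(1-\phi_B)$.

If $Z_B\ge\sqrt k$, Lemma \ref{lem:random} and \eqref{eq:phi} give $\bar\eps_B\le Ck^{-1}(1-\phi_B)+Ck^{-2}X_B^{\rm I}$. This implies \eqref{eq:goal} for large $k$.

If $Z_B<\sqrt k$, Lemma \ref{lem:random} shows that the right-hand side of \eqref{eq:goal} is at least $cZ_B/\sqrt k$. On the other hand, \eqref{eq:a} and $\sum_{y\in B\setminus\partial B}\Delta_y\le4\Var_B(m)$ give $\Var_B(a)\le CZ_B/\eta$. So the left-hand side is at most $CZ_B/(\eta k)$, and \eqref{eq:goal} again holds for large $k$. \qed

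\subsection{Contraction of the hidden parameter model}
We turn to bounded degree. The next lemma shows that raising $\Phi$ to the power $5/4$ absorbs the term $\omega_B/50$ in \eqref{eq:Phi}.

\begin{lemma}\label{lem:contraction}
If $\Var(u)=1$ and $\phi_B=\Var_B(u)$, then
\[
\sum_Bw_B\Big[1-\Big(1-\phi_B+\frac{\omega_B\phi_B}{50}\Big)^{5/4}\Big]\ge\gap_1(w).
\]
\end{lemma}
\begin{proof}
Let $r$ be as in Lemma \ref{lem:fold}, and let $\tilde u=(u,r/\sqrt{10})$. Then $1\le\Var(\tilde u)\le1.1$. By \eqref{eq:poincare}, it suffices to show that
\[
h_B\coloneqq\big(1-\phi_B+\tfrac{1}{50}\omega_B\phi_B\big)^{5/4}\le1-\frac{\Var_B(\tilde u)}{\Var(\tilde u)}=\frac{\Var(p_B\tilde u)}{\Var(\tilde u)} .
\]
Suppose that $\phi_B\le1/2$. By convexity, $(1-y)^{5/4}\le1-1.15y$ on $[0,1/2]$. So $h_B\le1-1.1\phi_B\le1-\Var_B(\tilde u)$, which is enough.

Suppose that $\phi_B>1/2$. Then $h_B\le0.85(1-\phi_B+\omega_B/50)$, because $0.52^{1/4}<0.85$. Since $\sum_xr_x^2=1$, Lemma \ref{lem:fold} gives $\omega_B\le\cM_B(r)\le3(1-\phi_B)+2\Var(p_Br)$. Therefore
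\[
h_B\le0.901(1-\phi_B)+0.034\Var(p_Br)\le\Var(p_B\tilde u)/1.1 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th:bounded}}\label{sec:proofbounded}
Suppose that $n\ge k^2$ and $\lambda\coloneqq\lambda_\mu(w)<\gamma\coloneqq\gap_1(w)$. Let $f$ and $N_j$ be as in Section \ref{sec:real}. We claim that, for $0\le j\le k$ and $0<\delta<1$,
\begin{equation}\label{eq:recursion}
N_j\le C\delta^{1/4}N_0+C\delta^{-5/4}\big(n^{-1/4}N_0+N_{j+1}\log n\big).
\end{equation}
This leads to a contradiction for large $n$. Indeed, if $N_{j+1}\le n^{-a}N_0$ with $0<a\le1/4$, the choice $\delta=n^{-a/2}$ gives $N_j\le n^{-a/9}N_0$ once $n$ is large in terms of $k$ and $a$. Starting from $N_{k+1}=0$, we reach $N_0<N_0$ after $k+1$ steps.

To prove \eqref{eq:recursion}, permute the coordinates of $f$ so that $N_j$ is attained at $\delta_{x_1}\otimes\dots\otimes\delta_{x_j}\otimes z^{j+1}\otimes\dots\otimes z^k$. Since $N_j>0$, the $x_i$ are distinct, and maximality forces each $z^i$ to be a centered unit vector. Start the model of Section \ref{sec:real} from these data, and update each block $B$ at rate $w_B$. Then $\Phi_0=k-j^2/n\ge1$.

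The matrix $Y_t$ is the Gram matrix of a map $u$ with $\Var_B(u)=\tr(q_BY_t)$ for all $B$. By \eqref{eq:Phi} and Lemma \ref{lem:contraction},
\[
S_t=e^{\gamma t}\,\Phi_t^{5/4}
\]
is a nonnegative supermartingale, and $S_0\le C$. Let $\tau=\inf\{t:\Phi_t\le\delta\}$.

Set $F_t=\langle f,\psi_t\rangle$. If the block $B$ is updated at time $t$, set $\hat F_t=\langle f,P_B\psi_{t-}\rangle$. Since $H_wf=\lambda f$, the process $e^{\lambda t}F_t+\sum_{t'\le t}e^{\lambda t'}(\hat F_{t'}-F_{t'})$ is a martingale, where the sum runs over update times. Stopping it at $\min\{\tau,t\}$ gives
\[
F_0=\E\big[e^{\lambda t}F_t;\,\tau>t\big]+\E\big[e^{\lambda\tau}\hat F_\tau;\,\tau\le t\big]+\E\sum_{t'<\tau,\ t'\le t}e^{\lambda t'}(\hat F_{t'}-F_{t'}).
\]
We have $|F_0|=N_j$, and we bound the three terms on the right.

The first is at most $N_0\delta^{-5/4}e^{(\lambda-\gamma)t}S_0$ in modulus, and tends to zero as $t\to\infty$.

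For the second, let $B$ be the block updated at time $\tau$. By \eqref{eq:Phi}, $\omega_B\le50\Phi_\tau/\delta$. Also $s/n^2\le\min\{\omega_B,1/n\}$. Hence \eqref{eq:terminal} gives
\[
e^{\lambda\tau}|\hat F_\tau|\le CN_0\big(\delta^{1/4}+\delta^{-5/4}n^{-1/4}\big)S_\tau,
\]
and $\E[S_\tau;\tau\le t]\le S_0$.

For the third, note that $e^{\lambda t'}\le\delta^{-5/4}S_{t'}$ for $t'<\tau$. Let $\tau_y=\inf\{t:E_t>y\}$. By \eqref{eq:error} and optional stopping, this term is bounded by $C\delta^{-5/4}N_{j+1}$ times
\[
\E\sum_{t'}S_{t'}(E_{t'}-E_{t'-})=\int_0^{k+k\log n}\E\big[S_{\tau_y};\,\tau_y<\infty\big]\,{\rm d}y\le C\log n .
\]
This proves \eqref{eq:recursion}, and with it the theorem. \qed

\begin{remark}
The assumption $k\ge3$ enters only through the exponent $3/2$ in \eqref{eq:terminal}. For $k=2$ that exponent becomes $1$, and the argument no longer produces the small factor $\delta^{1/4}$ in \eqref{eq:recursion}. This is why $(n-2,2)$ is left out of Theorem \ref{th:main}.
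\end{remark}

\end{document}
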